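\documentclass[12pt]{amsart}
\usepackage{amssymb,fullpage,euscript}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=magenta]{hyperref}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lm}[thm]{Lemma}
\newtheorem{cl}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\theoremstyle{definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{df}{Definition}

\newcommand{\g}{{\mathfrak g}}
\newcommand{\be}{{\mathfrak b}}
\newcommand{\te}{{\mathfrak t}}
\newcommand{\ut}{{\mathfrak u}}
\newcommand{\sln}{{\mathfrak{sl}}_n}
\newcommand{\gt}{\mathfrak}
\newcommand{\eus}{\EuScript}
\newcommand{\bbk}{\Bbbk}
\newcommand{\BP}{{\mathbb P}}
\newcommand{\BA}{{\mathbb A}}
\newcommand{\BZ}{{\mathbb Z}}
\newcommand{\co}{{\mathcal O}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cV}{{\mathcal V}}
\newcommand{\ap}{\alpha}
\newcommand{\Ad}{\mathrm{Ad}}
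\newcommand{\Wt}{\mathsf{Wt}}
\newcommand{\ov}{\overline}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\begin{document}

\title[Fibres of Mishchenko--Fomenko systems]{Fibres of Mishchenko--Fomenko systems, the nilpotent bicone, and the $\rho$-representation of the dual group}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{integrable systems, argument shift method, nilpotent bicone, Higgs bundles}
\subjclass[2020]{17B63, 14H70, 14L30, 17B08, 17B20}

\begin{abstract}
Let $\g$ be a semisimple Lie algebra and $\Phi_a$ the map given by the free generators of the Mishchenko--Fomenko subalgebra with a regular shift $a$. For semisimple $a$, we prove that all fibres of $\Phi_a$ are reduced and find the irreducible components of each of them. They are indexed by the weights of a subgroup of the dual torus in the representation $V(\rho^\vee)$ of the Langlands dual group. The multidegrees of the components of the zero fibre are the coefficients of a Baker--Akhiezer function. We also show that the components of the nilpotent bicone of $\sln$ correspond to the score sequences of tournaments.
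\end{abstract}
\maketitle

\section*{Introduction}

\noindent
Completeness of an integrable system is a property of its general fibres. The special fibres contain the equilibria of the flows, and the zero fibre controls the modules in which a quantisation of the system has an eigenvector. For the Gelfand--Tsetlin system on $\gt{gl}_n$, the fibres were studied by Kostant and Wallach~\cite{KW}, and Colarusso~\cite{Col} counted the components of their strongly regular parts. For an arbitrary semisimple Lie algebra, the basic systems come from the argument shift method~\cite{MF}. Panyushev and Yakimova~\cite{PY} proved that these are complete on all regular and all closed orbits, and they point to geometric properties parallel to those of the Gelfand--Tsetlin system as a further direction. In this paper we describe the fibres.

We work over an algebraically closed field $\bbk$ of characteristic zero. Let $G$ be an adjoint semisimple group with Lie algebra $\g$, of rank $l$ and with $N$ positive roots. For a regular $a\in\g\simeq\g^*$, the Mishchenko--Fomenko subalgebra $\eus F_a\subset\eus S(\g)$ has $b=N+l$ free generators, which define a map $\Phi_a:\g\to\BA^b$. If $a$ is nilpotent, then the zero fibre of $\Phi_a$ is a slice of the {\it nilpotent bicone}, the variety of pairs spanning a subspace of nilpotent elements. Charbonnel and Moreau~\cite{CM} proved that the bicone is a complete intersection, and Moreau~\cite{Mo} deduced that all fibres of $\Phi_a$ have dimension $N$. The irreducible components have remained unknown. Some of them come from parabolic subalgebras, and Crooks and R\"oser~\cite{CR} give a recursion for their number in the zero fibre, in which the number of the remaining components is undetermined.

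Suppose that $a$ is semisimple. Let $\check G$ be the Langlands dual group, $\check T$ its maximal torus, and $V(\rho^\vee)$ the simple $\check G$-module whose highest weight is the half-sum of the positive coroots of $\g$. Each point $c\in\BA^b$ has a monodromy group $W_c$, which is a subgroup of the Weyl group. Our main result, Theorem~\ref{main}, is a bijection
\[
 \{\text{irreducible components of }\Phi_a^{-1}(c)\}\ \longleftrightarrow\
 \{\text{weights of }\check T^{W_c}\text{ in }V(\rho^\vee)\}.
\]
It holds for every $c$ and in every type. In particular, the zero fibre has one component for each weight of $V(\rho^\vee)$; the extreme weights give the nilradicals of the Borel subalgebras containing $a$. All fibres are reduced (Corollary~\ref{reduced}), and this implies a multiplicity one theorem for the quantum version of $\eus F_a$ (Corollary~\ref{quantum}).

In Section~\ref{s:BA} we determine the multidegrees of the components of the zero fibre. Their generating function turns out to be the Baker--Akhiezer function of the trigonometric Calogero--Moser system.

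Section~\ref{s:bicone} deals with the nilpotent bicone. Its components are indexed by a set of dominant weights of $V(\rho^\vee)$. For $\sln$ all dominant weights occur, so the components correspond to the score sequences of tournaments on $n$ vertices. In type ${\sf G}_2$ the zero weight does not occur. Outside type {\sf A} we obtain only an upper bound for the number of components of the bicone, and the exact list is left open.

The method is to regard the pencil $x+ta$ as a Higgs field on the trivial bundle over $\BP^1$. For $\gt{gl}_n$ this is Beauville's approach~\cite{Be}, and Izosimov~\cite{Iz} used it to describe the fibres with a nodal spectral curve in terms of zonotopes. If arbitrary bundles are allowed, then the components are known from the work of Kazhdan and Lusztig~\cite{KL}, Goresky, Kottwitz and MacPherson~\cite{GKM}, and Ng\^o~\cite{Ngo}. Our task is to decide which of those components contain a trivial bundle. The closest earlier result that we know is due to Boixeda Alvarez~\cite{BA}, see Remark~\ref{springer}.

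\section{Mishchenko--Fomenko systems and Higgs bundles}\label{s:prelim}

\noindent
Fix a Borel subgroup $B=TU$ of $G$, with Lie algebra $\be=\te\oplus\ut$. Let $\Delta^+$ be the set of positive roots, $\ap_1,\dots,\ap_l$ the simple roots, and $W$ the Weyl group. The cocharacter lattice $\Lambda$ of $T$ is the character lattice of $\check T$. It contains the coroot lattice $Q^\vee$ and the monoid $Q^\vee_+$ generated by the positive coroots. The set $\Wt\subset\Lambda$ of weights of $V(\rho^\vee)$ has two standard descriptions:
\begin{equation}\label{wt}
 \Wt=\Big\{\rho^\vee-\sum_{\ap\in S}\ap^\vee\ \Big|\ S\subset\Delta^+\Big\}
 =\{\mu\in\Lambda\mid w\rho^\vee-\mu\in wQ^\vee_+\ \text{ for all } w\in W\}.
\end{equation}
The first one follows from the formula $\prod_{\ap>0}(e^{\ap^\vee/2}+e^{-\ap^\vee/2})$ for the character.

Let $\chi=(H_1,\dots,H_l)$ be given by homogeneous basic invariants of $\g$. For a regular $a\in\g$, the components of $\Phi=\Phi_a$ are the non-constant coefficients of the polynomials $t\mapsto H_i(x+ta)$. Thus a point $c\in\BA^b$ is a tuple of polynomials $c(t)$, its fibre is $\{x\mid\chi(x+ta)=c(t)\}$, and the origin corresponds to $\chi(ta)$. Dilations of $\g$ induce an action of $\bbk^\times$ on $\BA^b$ with positive weights.

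Call $x$ {\it strongly regular} if $x+ta$ is regular for all $t\in\bbk$. Such elements form an open conical set $\g^\circ$. By \cite{Bol}, see also \cite[Sect.\,1]{PY},
\begin{equation}\label{smooth}
 \Phi\ \text{ is smooth at } x\quad\Longleftrightarrow\quad x\in\g^\circ .
\end{equation}

\begin{lm}\label{cone}
Let $c\ne0$ and let $Y\subset\Phi^{-1}(c)$ be closed and irreducible. Then $\ov{\bbk^\times Y}\cap\Phi^{-1}(0)$ is non-empty and has pure dimension $\dim Y$.
\end{lm}
\begin{proof}
The cone $X=\ov{\bbk^\times Y}$ has dimension $\dim Y+1$ and is mapped into the curve $\ov{\bbk^\times c}$. A coordinate of $\BA^b$ that is non-zero at $c$ vanishes on this curve only at the origin. Hence $X\cap\Phi^{-1}(0)$ is the zero set of one non-zero function on $X$, and it contains $0$.
\end{proof}

\subsection{Framed Higgs bundles}
Let $\co(1)=\co_{\BP^1}(\infty)$, trivialised at $\infty$ by $t$.

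\begin{df}
A {\it framed Higgs bundle} is a $G$-bundle $E$ on $\BP^1$ with a section $L$ of $\mathrm{ad}\,E\otimes\co(1)$ and a trivialisation of $E_\infty$ that identifies $L(\infty)$ with $a$.
\end{df}

We have $\chi(L)\in\BA^b$. If $E$ is trivial, then $L=x+ta$ for a unique $x\in\g$. Triviality of a $G$-bundle on $\BP^1$ is an open condition in families. So $\g$ is an open part of the moduli space of framed Higgs bundles.

A $G$-bundle is trivial over $\BA^1$ and over the formal disc at $\infty$. By Beauville--Laszlo gluing, which also works in families, a framed Higgs bundle is therefore given by
\[
 L_0\in\g[t],\qquad L_\infty\in ta+\g[[t^{-1}]],\qquad g\in G(\!(t^{-1})\!),\qquad \Ad(g)L_\infty=L_0 .
\]
Changes of trivialisation multiply the {\it gluing function} $g$ on the left by $G[t]$, and on the right by the elements of $G[[t^{-1}]]$ that are equal to $1$ at $\infty$.

A $B$-reduction of $E$ has {\it degree} $d\in\Lambda$ if the line bundle attached to each character $\lambda$ of $T$ has degree $-\lambda(d)$. A gluing function in $U(\!(t^{-1})\!)\,t^{-d}$ defines a reduction of degree $d$. A reduction of the trivial bundle is a map $\BP^1\to G/B$, and its degree lies in $Q^\vee_+$.

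Let $x_{\pm\ap}$ be the root subgroups given by a homomorphism $\mathrm{SL}_2\to G$ attached to a root $\ap$. For $s\in\bbk^\times$, the identity
\[
\begin{pmatrix}1&s/t\\0&1\end{pmatrix}=
\begin{pmatrix}0&s\\-1/s&t\end{pmatrix}
\begin{pmatrix}1&0\\ 1/(st)&1\end{pmatrix}
\begin{pmatrix}t&0\\0&1/t\end{pmatrix}
\]
shows that
\begin{equation}\label{sl2}
 x_\ap(s/t)\in G[t]\cdot x_{-\ap}(s^{-1}/t)\,t^{\ap^\vee}.
\end{equation}

\subsection{Translations}
From here to the end of Section~\ref{s:BA}, the shift $a$ is a regular element of $\te$. The map $\chi|_\te$ is \'etale at $a$. Hence each $c\in\BA^b$ has a unique lift
\[
 \gamma_c\in ta+\te[[t^{-1}]],\qquad \chi(\gamma_c)=c(t).
\]
If $\chi(L)=c$, then we can choose the trivialisation at $\infty$ so that $L_\infty=\gamma_c$. This choice is unique up to the elements of $T[[t^{-1}]]$ that are equal to $1$ at $\infty$. For $\nu\in\Lambda$, replacing $g$ by $gt^\nu$ therefore defines an automorphism $\tau_\nu$ of the moduli space of framed Higgs bundles. It preserves $c$ and does not change $(E,L)$ over $\BA^1$.

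\section{The zero fibre and the weights of $V(\rho^\vee)$}\label{s:zero}

\noindent
For $h\in\te$, set $Z(h)=\Phi^{-1}(\Phi(h))$, and let $Z=Z(0)$ be the zero fibre. The linear generators of $\eus F_a$ span $\te$. Hence every $x\in Z(h)$ has $\te$-component $x_\te=h$.

Suppose that $\chi(L)=\chi(h+ta)$. Over $\bbk(t)$, the element $L$ is regular semisimple. It lies in exactly one Borel subalgebra in which its image in the abstract Cartan subalgebra is $h+ta$. This Borel subalgebra extends to a $B$-reduction over $\BP^1$, which we call {\it canonical}. Let $Z^d(h)$ be the set of $x\in Z(h)$ whose canonical reduction has degree $d$.

For $n\in\ut$ there is a unique $u_n\in U(\bbk(t))$ with $\Ad(u_n)(h+ta)=h+ta+n$. The coefficients of its expansion at $\infty$ are polynomials in $n$. Let $E(n,d)$ be the framed Higgs bundle given by
\[
 L_0=h+ta+n,\qquad L_\infty=h+ta,\qquad g=u_n\,t^{-d}.
\]
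Its canonical reduction has degree $d$, and $\tau_\nu E(n,d)=E(n,d-\nu)$.

\begin{lm}\label{normal}
A framed Higgs bundle with $\chi(L)=\chi(h+ta)$ is isomorphic to $E(n,d)$ for a unique pair $(n,d)\in\ut\times\Lambda$. Consequently, $Z^d(h)$ is the image of an open subset of\/ $\ut$, possibly empty, under an injective morphism.
\end{lm}
\begin{proof}
Take $L_\infty=h+ta$ and trivialise the canonical reduction over $\BA^1$. Then $L_0\in h+ta+\ut[t]$, and the trivialisation is unique up to $B[t]=T\cdot U[t]$. Conjugation by $x_\ap(p(t))$ changes the $\ap$-coordinate of $L_0$ by $-\ap(h+ta)p(t)$ and otherwise affects only roots of greater height. The polynomial $\ap(h+ta)$ has degree one. By division with remainder and induction on height, a unique element of $U[t]$ brings $L_0$ to the form $h+ta+n$ with a constant $n$.

Now $g=u_ns$ with $s\in T(\!(t^{-1})\!)$. Write $s=s_0\,t^{-d}s_1$, where $s_0\in T$ and $s_1\in T[[t^{-1}]]$ is equal to $1$ at $\infty$. The factor $s_1$ is absorbed at $\infty$. The factor $s_0$ is removed by a constant change of trivialisation over $\BA^1$, and this uses up the remaining freedom. The open subset in the last assertion consists of those $n$ for which $E(n,d)$ is trivial.
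\end{proof}

Thus each non-empty $Z^d(h)$ is irreducible of dimension $N$. If $h=0$, then $x+ta$ is regular semisimple for $t\ne0$, and $x$ is conjugate to $n$. So the point of $Z$ given by $(n,d)$ is strongly regular exactly when $n$ is a regular nilpotent element. In particular, $\g^\circ$ meets every non-empty $Z^d(0)$ in a dense subset.

\begin{prop}\label{necessary}
If $Z^d(0)\ne\varnothing$, then $\rho^\vee-d\in\Wt$.
\end{prop}
\begin{proof}
Take a strongly regular $x\in Z^d(0)$. The construction above can be carried out for each Borel subalgebra $w\be$. It yields a degree $d_w\in wQ^\vee_+$, with $d_1=d$. By \eqref{wt}, it suffices to show that $w\rho^\vee-d_w$ does not depend on $w$. All the $w\be$ play the same part, so it is enough to compare $w=1$ with the reflection $r$ in a simple root $\ap$.

The $\ap$-coordinate of $n$ is non-zero, because $n$ is regular. Hence $u_n=x_\ap(s/t)u'$, where $s\ne0$ and $u'$ lies in the unipotent radical of the minimal parabolic subgroup attached to $\ap$. By \eqref{sl2},
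\[
 u_n t^{-d}\in G[t]\cdot(rUr^{-1})(\!(t^{-1})\!)\,t^{\ap^\vee-d}.
\]
Therefore $d_r=d-\ap^\vee$. Since $r\rho^\vee=\rho^\vee-\ap^\vee$, the claim follows.
\end{proof}

So $Z$ is a finite disjoint union of irreducible sets of dimension $N$, and $\g^\circ\cap Z$ is dense in $Z$. To prove the converse of Proposition~\ref{necessary}, we first move $h$ into general position, where the singular points of the pencil separate.

\begin{prop}\label{sufficient}
If $\rho^\vee-d\in\Wt$, then $Z^d(0)\ne\varnothing$.
\end{prop}
\begin{proof}
By \eqref{wt}, $d=\sum_{\ap\in S}\ap^\vee$ for some $S\subset\Delta^+$. Choose $h\ne0$ such that the zeros $t_\ap$ of the polynomials $\ap(h+ta)$, $\ap\in\Delta^+$, are pairwise distinct. Set $z_\ap=t-t_\ap$.

For $s\in\bbk$, modify the trivial bundle with Higgs field $h+ta$ as follows. At $\infty$, replace the standard lattice by its translate under $t^{-d}$. At $t_\ap$, for $\ap\in S$, replace it by its translate under
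\[
 g_\ap(s)=z_\ap^{-\ap^\vee}\,x_{-\ap}(s/z_\ap).
\]
The element $\Ad(g_\ap(s)^{-1})(h+ta)$ has no pole at $t_\ap$, since $\ap(h+ta)$ vanishes there. We obtain a family of framed Higgs bundles $E_s$ with invariants $\chi(h+ta)$.

The bundle $E_0$ is induced from a $T$-bundle of degree $d-\sum_{\ap\in S}\ap^\vee=0$. Hence $E_0$ is trivial, and so is $E_s$ for general $s$. Taking inverses in \eqref{sl2}, we get $g_\ap(s)\in x_\ap(s^{-1}/z_\ap)\,G[z_\ap]$ for $s\ne0$. The modifications at the points $t_\ap$ are then made by elements of $U$, so the canonical reduction of $E_s$ has degree $d$. Thus $Z^d(h)\ne\varnothing$.

It remains to pass from $h$ to $0$. Consider the closed cone
\[
 \eus Z=\{x\mid\chi(x+ta)=\chi(x_\te+ta)\}=\bigcup_{h'\in\te}Z(h').
\]
Over the set of regular elements, the Grothendieck--Springer resolution is the fibre product $\g_{\sf reg}\times_{\te/W}\te$. The canonical reductions therefore form a morphism $(\eus Z\cap\g^\circ)\times\BP^1\to G/B$, and their degree is locally constant on $\eus Z\cap\g^\circ$.

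Let $X\subset\eus Z$ be the closure of $\bbk^\times Z^d(h)$. By Lemma~\ref{cone}, $X$ contains an irreducible component of $Z$, and hence a strongly regular point $x\in Z$. The set $X\cap\g^\circ$ is then non-empty and irreducible, and it meets $Z^d(h)$. It follows that $x\in Z^d(0)$.
\end{proof}

For $\mu\in\Lambda$, let $Z_\mu$ be the closure of $Z^{\rho^\vee-\mu}(0)$. We have proved the following.

\begin{thm}\label{zero}
Let $a$ be regular semisimple. The irreducible components of $\Phi_a^{-1}(0)$ are the varieties $Z_\mu$ with $\mu\in\Wt$. They are pairwise distinct, have dimension $N$, and meet $\g^\circ$. \qed
\end{thm}

A reduction of degree $0$ is constant. Hence $Z_{\rho^\vee}=\ut$, and by the proof of Proposition~\ref{necessary}, $Z_{w\rho^\vee}=w\ut$. The zero fibre has $7$, $12$ and $31$ components in types ${\sf A}_2$, ${\sf B}_2$ and ${\sf G}_2$, respectively.

\begin{cl}\label{reduced}
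If $a$ is regular semisimple, then every fibre of $\Phi_a$ is a reduced complete intersection in which the strongly regular points are dense.
\end{cl}
\begin{proof}
Let $Y$ be an irreducible component of a fibre. Then $\dim Y\ge\dim\g-b=N$. By Lemma~\ref{cone} and Theorem~\ref{zero}, $\dim Y=N$ and $\ov{\bbk^\times Y}$ contains some $Z_\mu$. Since $\g^\circ$ is open and conical, it meets $Y$. Thus the fibre is a complete intersection, and it is generically smooth by \eqref{smooth}. Hence it is reduced.
\end{proof}

\begin{rmk}\label{springer}
{\sf (i)} Semisimplicity of $a$ is necessary here. If $a$ is regular but not semisimple, we may assume that $a\in\be$ and that, for some simple root $\ap$, we have $\ap(a_\te)=0$ while the $\ap$-coordinate of $a$ is non-zero. For any $x\in\ut$, the $\ap$-coordinate of some $x+ta$ vanishes. That element lies in infinitely many Borel subalgebras, so it is singular. By \cite{Mo} and \eqref{smooth}, $\ut$ is a non-reduced component of the zero fibre.

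{\sf (ii)} The variety $Z$ is the intersection of the affine Springer fibre of $ta$ with the big cell of the affine Grassmannian. For $h=0$, Lemma~\ref{normal} is the usual paving of that fibre by affine spaces, cf.~\cite{KL,GKM}. Theorem~\ref{zero} lists its components that pass through the base point. For the affine flag variety, the torus-fixed points on the components are described in~\cite{BA}.
\end{rmk}

By \cite{Ryb,FFT}, there is a commutative subalgebra $\eus A_a\subset\eus U(\g)$ with $\mathrm{gr}\,\eus A_a=\eus F_a$.

\begin{cl}\label{quantum}
Let $a$ be regular semisimple and let $\zeta$ be a character of $\eus A_a$. At most $|\Wt|$ simple $\g$-modules of Gelfand--Kirillov dimension $N$ contain a $\zeta$-eigenvector. In each of them, this eigenvector is unique up to a scalar.
\end{cl}
\begin{proof}
Set $M=\eus U(\g)/\eus U(\g)\ker\zeta$. By Corollary~\ref{reduced}, $\mathrm{gr}\,M$ is a quotient of the reduced ring $\bbk[Z]$. So $M$ has multiplicity at most one along each $Z_\mu$. Suppose that $M_1,\dots,M_r$ are non-isomorphic simple modules of dimension $N$, and that $M_j$ contains $k_j\ge1$ linearly independent $\zeta$-eigenvectors. By Quillen's lemma and the density theorem, $M$ maps onto $\bigoplus_j M_j^{\oplus k_j}$. Multiplicities are additive, and each $M_j$ has positive multiplicity along some $Z_\mu$. Hence all $k_j$ are equal to $1$, and $r\le|\Wt|$.
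\end{proof}

\section{Arbitrary fibres and monodromy}\label{s:all}

\noindent
The coordinates of $\gamma_c$ generate a finite Galois extension of $\bbk(t)$. Its Galois group permutes the lifts $w\gamma_c$ of $c$ and is thereby a subgroup $W_c\subset W$. This is the {\it monodromy group} of $c$. Set
\[
 \Lambda_c=\sum_{w\in W_c}(w-1)\Lambda .
\]
Then $\Lambda/\Lambda_c$ is the character group of the fixed point subgroup $\check T^{W_c}$.

Let $\cM\to\BA^b$ be the moduli stack of framed Higgs bundles such that $L$ is regular at every point of $\BP^1$. It contains $\g^\circ$ as an open subset and is preserved by the translations $\tau_\nu$. We use the following result of Ng\^o.

\begin{prop}[{\cite[\S\S\,4.3, 4.10, 5.5]{Ngo}}]\label{ngo}
The morphism $\cM\to\BA^b$ is smooth and has a section. For each $c$, the group $\Lambda$ acts transitively on the set of connected components of the fibre $\cM_c$, with stabiliser $\Lambda_c$. \qed
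\end{prop}

We indicate how this statement matches the reference. Let $J_c$ be the group scheme of regular centralisers over $\BP^1$ attached to $c$. Since $\rho^\vee\in\Lambda$, the Kostant section is defined for the twist by $\co(1)$. It identifies $\cM_c$ with the stack of $J_c$-torsors trivialised at $\infty$. Smoothness follows from the vanishing of $H^2$ on a curve. The framing does not change the set of components, because the fibre of $J_c$ at $\infty$ is $T$.

All fibres of $J_c$ are connected, because $G$ is adjoint. Its generic fibre is a torus with cocharacter lattice $\Lambda$, on which the Galois group acts through $W_c$. For such a group scheme, the group of components of the stack of torsors is $\Lambda/\Lambda_c$, and the torsor glued by $t^\nu$ has class $\nu$. See also \cite[Lemma~16]{He} for this fact over an arbitrary ground field.

\begin{thm}\label{main}
Let $a$ be regular semisimple and $c\in\BA^b$. The irreducible components of $\Phi_a^{-1}(c)$ are in bijection with the image of\/ $\Wt$ in $\Lambda/\Lambda_c$, that is, with the set of weights of\/ $\check T^{W_c}$ in $V(\rho^\vee)$.
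\end{thm}
\begin{proof}
For $c=0$ the monodromy group is trivial. By Lemma~\ref{normal} and Proposition~\ref{ngo}, the connected components of $\cM_0$ are the sets $\{E(n,d)\mid n\text{ regular}\}$ with $d\in\Lambda$. Choose a section $\sigma$ of $\cM\to\BA^b$ such that $\sigma(0)$ has $d=\rho^\vee$.

For $\mu\in\Lambda$, let $\cM^\mu_c$ be the connected component of $\cM_c$ containing $\tau_\mu\sigma(c)$. Since $\cM\to\BA^b$ is smooth, the union $\cM^\mu$ of these components over all $c$ is open; see \cite[15.6.5]{EGA}, and \cite{Rom} for stacks. Rescaling $t$ extends the dilations of $\g^\circ$ to an action of $\bbk^\times$ on $\cM$. This action preserves $\cM^\mu$, because the points $s\cdot\tau_\mu\sigma(s^{-1}c)$, $s\in\bbk^\times$, form a connected family in $\cM_c$. Hence
\[
 \cV_\mu=\cM^\mu\cap\g^\circ
\]
is an open conical subset of $\g$, and $\cV_\mu\cap Z=Z^{\rho^\vee-\mu}(0)\cap\g^\circ$.

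Let $\mu\in\Wt$. By \eqref{smooth} and Theorem~\ref{zero}, the set $\Phi(\cV_\mu)$ is open, stable under $\bbk^\times$, and contains the origin. So it is the whole of $\BA^b$. Thus $\cV_\mu\cap\Phi^{-1}(c)$ is non-empty. It is open in $\Phi^{-1}(c)$ and also in $\cM_c^\mu$, which is smooth and connected. Its closure $Y_\mu$ is therefore an irreducible component of $\Phi^{-1}(c)$. We have $Y_\mu=Y_{\mu'}$ if and only if $\cM_c^\mu=\cM_c^{\mu'}$, and by Proposition~\ref{ngo} this means that $\mu-\mu'\in\Lambda_c$.

Finally, let $Y$ be any irreducible component of $\Phi^{-1}(c)$. As in Corollary~\ref{reduced}, the cone $\ov{\bbk^\times Y}$ contains $Z_\mu$ for some $\mu\in\Wt$. The open conical set $\cV_\mu$ then meets $Y$, and so $Y=Y_\mu$.
\end{proof}

An element of $\check T$ acts on $V(\rho^\vee)$ by a scalar only if it is central. This gives a criterion for irreducibility.

\begin{cl}
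The fibre $\Phi_a^{-1}(c)$ is irreducible if and only if\/ $\check T^{W_c}$ is the centre of $\check G$. No fibre has more than $|\Wt|$ components. \qed
\end{cl}

\begin{ex}
Let $\g=\sln$, and suppose that the spectral curve $\det(x+ta-y)=0$ has irreducible components of degrees $n_1,\dots,n_r$. These numbers are the sizes of the orbits of $W_c\subset S_n$, and $\Lambda/\Lambda_c=\BZ^r/\BZ(n_1,\dots,n_r)$. By \eqref{wt}, the components of the fibre correspond to the distinct subset sums of the vectors $\varepsilon_i-\varepsilon_j$ with $i<j$, each taken $n_in_j$ times. By \cite{St}, their number equals the number of forests in the graph on $r$ vertices with $n_in_j$ edges between $i$ and $j$. For nodal curves this agrees with~\cite{Iz}. The zero fibre has $2,7,38,291$ components for $n=2,3,4,5$.
\end{ex}

\section{Multidegrees and the Baker--Akhiezer function}\label{s:BA}

\noindent
The torus $T\times\bbk^\times$ acts on $\g$ by $(s,z)\cdot x=z\Ad(s)x$, and it preserves each $Z_\mu\subset\te^\perp$. The multidegree of $Z_\mu$ in $\te^\perp$ is a form of degree $N$ on $\te\oplus\bbk$. Let $P_\mu(\xi)$ be its value at $(\xi,1)$. Then $P_\mu(0)=\deg Z_\mu$, and
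\[
 P_{\rho^\vee}(\xi)=\prod_{\ap>0}(1-\ap(\xi)).
\]
Put $P_\mu=0$ for $\mu\notin\Wt$. Consider the polynomial function
\[
 \Psi(\xi)=\sum_{\mu\in\Wt}P_\mu(\xi)\,e^\mu
\]
on $\te$, with values in the group algebra $\bbk[\Lambda]$.

\begin{thm}\label{BA}
For every root $\ap$, we have
\begin{equation}\label{axiom}
 \Psi(\xi)=e^{\ap^\vee}\,\Psi(\xi+\ap^\vee)\qquad\text{whenever }\ \ap(\xi)=-1 .
\end{equation}
Moreover, $\Psi$ is the only solution of \eqref{axiom} that has degree at most $N$ in $\xi$, is supported on $\Wt$, and has coefficient $\prod_{\ap>0}(1-\ap(\xi))$ at $e^{\rho^\vee}$.
\end{thm}
\begin{proof}
Let $S$ be the identity component of the stabiliser of a root vector $e_\ap$ in $T\times\bbk^\times$. Its Lie algebra is spanned by the vectors $(\xi,1)$ with $\ap(\xi)=-1$, and its fixed space in $\te^\perp$ is $\bbk e_\ap$. Degenerate $Z_\mu$ to its normal cone along this line and restrict to a general fibre. This gives, for $\ap(\xi)=-1$,
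\begin{equation}\label{mult}
 P_\mu(\xi)=m_\ap(Z_\mu)(\xi)\cdot\prod_{\beta\ne\ap}(1+\beta(\xi)),
\end{equation}
where $\beta$ runs over the roots and $m_\ap(Z_\mu)$ is the equivariant multiplicity of $Z_\mu$ along the line. This multiplicity depends only on the local ring of $Z_\mu$ at the generic point of the line, with its $S$-action. It vanishes if the line is not contained in $Z_\mu$. See \cite{Ros} and \cite[\S\,4]{Br}.

The points of $\bbk^\times e_\ap\subset Z$ have the gluing functions $x_\ap(s/t)$ with $s\ne0$. By \eqref{sl2}, the translation $\tau_{-\ap^\vee}$ takes $\bbk^\times e_\ap$ onto $\bbk^\times e_{-\ap}$. It therefore induces an isomorphism between open neighbourhoods of these sets in $Z$, under which $Z_\mu$ corresponds to $Z_{\mu-\ap^\vee}$. An element $(s,z)$ of the torus acts on gluing functions by $g(t)\mapsto s\,g(t/z)\,s^{-1}$. Hence
\[
 \tau_\nu\circ(s,z)=(sz^{-\nu},z)\circ\tau_\nu,
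\]
and so $m_\ap(Z_\mu)(\xi)=m_{-\ap}(Z_{\mu-\ap^\vee})(\xi+\ap^\vee)$. Since $\xi+\ap^\vee$ is the reflection of $\xi$ in $\ap$, the product in \eqref{mult} has the same value for $(\ap,\xi)$ and for $(-\ap,\xi+\ap^\vee)$. Thus $P_\mu(\xi)=P_{\mu-\ap^\vee}(\xi+\ap^\vee)$, which is \eqref{axiom}.

For uniqueness, let $\Theta\ne0$ be the difference of two such solutions and $\Theta'$ its highest homogeneous part in $\xi$. By \eqref{axiom}, $(1-e^{\ap^\vee})\Theta'$ vanishes on the hyperplane $\ap=0$. Hence $\Theta$ has degree $N$ and $\Theta'=R\prod_{\ap>0}\ap$ with $0\ne R\in\bbk[\Lambda]$.

Modulo $1-e^{\ap^\vee}$, condition \eqref{axiom} says that $\Theta(\xi-\ap^\vee/2)=\Theta(\xi+\ap^\vee/2)$ on this hyperplane. The terms of degree $N-1$ show that the derivative of $\Theta'$ along $\ap^\vee$ vanishes there. Hence $1-e^{\ap^\vee}$ divides $R$. These divisors are pairwise coprime for $\ap>0$, so $R$ is a multiple of
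\[
 \delta=e^{\rho^\vee}\prod_{\ap>0}(1-e^{-\ap^\vee}).
\]
The Newton polytope of $\delta$ is the convex hull of $\Wt$, and $R$ is supported on $\Wt$. So $R$ is a constant multiple of $\delta$. But the coefficient of $e^{\rho^\vee}$ in $R$ is zero, a contradiction.
\end{proof}

\begin{rmk}
In terms of $\psi(\xi)=e^\xi\,\Psi(\xi)$, condition \eqref{axiom} reads $\psi(\xi-\ap^\vee/2)=\psi(\xi+\ap^\vee/2)$ for $\ap(\xi)=0$. Up to normalisation, this is the definition of the Baker--Akhiezer function of the trigonometric Calogero--Moser system with multiplicity one, see \cite{CV,Ch}. Relations of this kind describe the equivariant homology of affine Springer fibres in~\cite{GKM}, and the connection of that homology with Cherednik algebras is studied in~\cite{BL}.
\end{rmk}

\begin{ex}
For $\gt{sl}_3$, the scheme $Z$ is defined in $\te^\perp$ by two quadrics and a cubic, so $\sum_\mu P_\mu=12$. Subtracting the multidegrees of the six nilradicals, we find $P_0(\xi)=6-\sum_{\ap>0}\ap(\xi)^2$. For $\ap_1(\xi)=-1$ and $\ap_2(\xi)=y$, both $P_0(\xi)$ and $P_{-\ap_1^\vee}(\xi+\ap_1^\vee)$ are equal to $2(2-y)(1+y)$, in agreement with \eqref{axiom}.
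\end{ex}

\section{The nilpotent bicone}\label{s:bicone}

\noindent
Let $\mathcal N\subset\g$ be the nilpotent cone. The nilpotent bicone is
\[
 \gt N=\{(x,y)\in\g\times\g\mid \bbk x+\bbk y\subset\mathcal N\}.
\]
By \cite[Thm~1.2]{CM}, $\gt N$ has pure dimension $3N$, and each of its components projects onto $\mathcal N$. Now take for $a$ the regular nilpotent element $e=\sum_i e_{\ap_i}$, and set $Z_e=\Phi_e^{-1}(0)$. The stabiliser $G^e=\exp\g^e$ is connected. Hence the components of $\gt N$ correspond bijectively to those of $Z_e$, and $\dim Z_e=N$.

For $x\in Z_e$, the pencil $L=x+te$ lies in a unique Borel subalgebra over $\bbk(t)$. This defines a map $\phi_x:\BP^1\to G/B$ with $\phi_x(\infty)=B$. Let $d\in Q^\vee_+$ be its degree, and set $\mu(x)=\rho^\vee-d$. The $\ap_i$-component of $L$ is a section of $\co(1-\ap_i(d))=\co(\ap_i(\mu(x)))$ that does not vanish at $\infty$. So $\mu(x)$ is dominant, and therefore it belongs to $\Wt$.

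\begin{prop}\label{strata}
The irreducible components of $Z_e$ are the closures of the non-empty sets $Z_{e,\mu}=\{x\in Z_e\mid\mu(x)=\mu\}$. Thus the components of $\gt N$ are indexed by a set of dominant weights of $V(\rho^\vee)$.
\end{prop}
\begin{proof}
It suffices to show that each non-empty $Z_{e,\mu}$ is irreducible and has dimension at least $N$.

Let $x\in Z_{e,\mu}$. The orbit map $G\to Ge$ is smooth, so we may take $L_\infty=te$. Trivialising the reduction $\phi_x$ over $\BA^1$, we may take $L_0\in\ut[t]$, where the $\ap_i$-coordinate of $L_0$ is monic of degree $\ap_i(\mu)$. The map $B\to Be$ is a torsor under the unipotent group $G^e$ over an affine variety, so it has a section. Applying this section to $L_0/t$, we get an element $g(L_0)\in B(\!(t^{-1})\!)$ that conjugates $te$ to $L_0$ and depends algebraically on $L_0$. Every gluing function is then equivalent to $g(L_0)\exp\eta$ for some $\eta\in\g^e[t]$.

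Conversely, any such pair $(L_0,\eta)$ defines a framed Higgs bundle, which gives a point of $Z_{e,\mu}$ if the bundle is trivial. The pairs form an increasing union of affine spaces, and triviality is an open condition. Hence $Z_{e,\mu}$ is an increasing union of irreducible sets, and so it is irreducible.

The maps $\phi:\BP^1\to G/B$ of degree $d=\rho^\vee-\mu$ with $\phi(\infty)=B$ form a smooth variety of dimension $D=\sum_{\ap>0}\ap(d)$. Let $\ut_\phi$ be the bundle of nilradicals along $\phi$. For $x\in\g$, the image of $x+te$ in $(\g/\ut_\phi)\otimes\co(1)$ vanishes at $\infty$, so it is a section of $\g/\ut_\phi$. This bundle is globally generated, of rank $b$ and degree $D$. Hence the condition $x+te\in\ut_{\phi(t)}$ is locally given by $b+D$ equations on $(x,\phi)$. The projection to $\g$ maps the set of solutions bijectively onto $Z_{e,\mu}$. Therefore $\dim Z_{e,\mu}\ge\dim\g+D-(b+D)=N$.
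\end{proof}

\subsection{Type {\sf A}}
By a {\it nilpotent flag of type} $(\ell_1,\dots,\ell_n)$ we mean a vector bundle $E$ on $\BP^1$, subbundles $0=F_0\subset\dots\subset F_n=E$ with $F_r/F_{r-1}\simeq\co(\ell_r)$, and a map $L:E\to E(1)$ of generic rank $n-1$ such that $L(F_r)\subset F_{r-1}(1)$.

The deformation used in the next proof is the one by which the KP flows move a point into the big cell, cf.~\cite{SW}.

\begin{lm}\label{flag}
Suppose that $\ell_{r+1}\le\ell_r+1$ for all $r<n$ and that $\ell_1+\dots+\ell_r\le0$ for all $r\le n$. Then there is a nilpotent flag of type $(\ell_1,\dots,\ell_n)$ with $H^0(E(-1))=0$.
\end{lm}
\begin{proof}
The case $n=1$ is clear. By induction, there is a nilpotent flag $(E',L')$ of type $(\ell_1,\dots,\ell_{n-1})$ with $H^0(E'(-1))=0$. We first extend it.

The cokernel $C$ of $L':E'(-\ell_n)\to E'(1-\ell_n)$ maps onto $\co(\ell_{n-1}+1-\ell_n)$ with a torsion kernel. So $C$ has a global section whose image in this line bundle is non-zero. Lift it to sections $\sigma_0,\sigma_\infty$ of $E'(1-\ell_n)$ on the two standard charts. On their intersection, $\sigma_\infty-\sigma_0=L'\epsilon$ for some section $\epsilon$ of $E'(-\ell_n)$. The matrix $\left(\begin{smallmatrix}1&\epsilon\\0&1\end{smallmatrix}\right)$ then conjugates $\left(\begin{smallmatrix}L'&\sigma_\infty\\0&0\end{smallmatrix}\right)$ to $\left(\begin{smallmatrix}L'&\sigma_0\\0&0\end{smallmatrix}\right)$. Gluing $E'\oplus\co(\ell_n)$ by this matrix, we get a nilpotent flag of the required type with $F_{n-1}=E'$.

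Among all flags of this type with $H^0(F_{n-1}(-1))=0$, choose one for which $h^0(E(-1))$ is minimal. Assume that there is a non-zero $v\in H^0(E(-1))$. The Euler characteristic of $E(-1)$ is $\deg E\le0$. By Serre duality, there is a non-zero $w\in H^0(E^*(-1))$. Since $v$ is not a section of $F_{n-1}(-1)$, it is generically a cyclic vector for $L$. Hence
\[
 0\ne\langle w,L^kv\rangle\in H^0(\co(k-2))
\]
for some $k$, and necessarily $k\ge2$. Choose a \v Cech cocycle $\eta$ of $\co(-k)$ that pairs non-trivially with this section.

Reglue $E$ by $\exp(s\eta L^k)$, where $s\in\bbk$. This automorphism commutes with $L$, preserves the flag, and is trivial on its successive quotients. We obtain a family $E_s$ of nilpotent flags of the same type. The obstruction to extending $v$ to first order in $s$ is the class of $\eta L^kv$ in $H^1(E(-1))$. It is non-zero, as its pairing with $w$ shows. Therefore $h^0(E_s(-1))<h^0(E(-1))$ for general $s$. The condition $H^0(F_{n-1}(-1))=0$ is open, so this contradicts minimality.
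\end{proof}

\begin{thm}\label{bicone}
The irreducible components of the nilpotent bicone of $\sln$ are in bijection with the dominant weights of $V(\rho^\vee)$, that is, with the score sequences of tournaments on $n$ vertices.
\end{thm}
\begin{proof}
Let $\mu\in\Wt$ be dominant, and write $\mu-\rho^\vee=(\ell_1,\dots,\ell_n)\in\BZ^n$ with $\sum\ell_r=0$. Dominance means that $\ell_{r+1}\le\ell_r+1$, and $\rho^\vee-\mu\in Q^\vee_+$ means that the partial sums are non-positive. Lemma~\ref{flag} gives a nilpotent flag with $\deg E=0$ and $H^0(E(-1))=0$. Such a bundle is trivial, so $L$ is a pencil of nilpotent matrices whose general member is regular. After a change of coordinate on $\BP^1$ and a conjugation, $L=x+te$ with $\mu(x)=\mu$. Now Proposition~\ref{strata} applies.

The integers $s_r=n-r+\ell_r$ form a non-increasing sequence dominated by $(n-1,\dots,1,0)$. By Landau's theorem~\cite{La}, such sequences are exactly the score sequences.
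\end{proof}

For $n=2,\dots,8$, the numbers of components are $1,2,4,9,22,59,167$. The last example shows that Theorem~\ref{bicone} does not carry over to all types.

\begin{ex}
Let $\g$ be of type ${\sf G}_2$, so that $0\in\Wt$. If $\mu(x)=0$, then $x+te$ is regular at every point of $\BP^1$. The trivial bundle is then a twist of the Kostant section by a torsor under the regular centraliser. For the Kostant section, a root $\beta$ gives the line bundle $\co(-\mathrm{ht}\,\beta)$. The centraliser is $\co(-1)\oplus\co(-5)$, where the second summand corresponds to the highest root $\theta$. Since $H^1(\co(-1))=0$, the structure group of the twist reduces to $T\ltimes x_\theta(\bbk)$. This group normalises the root space of $-\ap_1$, where $\ap_1$ is the short simple root. So the adjoint bundle contains $\co(1)$ and cannot be trivial. Thus $Z_{e,0}=\varnothing$.
\end{ex}

\begin{thebibliography}{GKM}

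\bibitem[Be]{Be} A.~Beauville, Jacobiennes des courbes spectrales et syst\`emes hamiltoniens compl\`etement int\'egrables, {\it Acta Math.} {\bf 164} (1990).

\bibitem[BA]{BA} P.~Boixeda Alvarez, Fix points and components of equivalued affine Springer fibers, preprint (2019).

\bibitem[BL]{BL} P.~Boixeda Alvarez and I.~Losev, Affine Springer fibers, Procesi bundles, and representations, {\it Duke Math. J.} {\bf 173} (2024).

\bibitem[Bo]{Bol} A.\,V.~Bolsinov, Commutative families of functions related to consistent Poisson brackets, {\it Acta Appl. Math.} {\bf 24} (1991).

\bibitem[Br]{Br} M.~Brion, Equivariant Chow groups for torus actions, {\it Transform. Groups} {\bf 2} (1997).

\bibitem[Ch]{Ch} O.\,A.~Chalykh, Bispectrality for the quantum Ruijsenaars model and its integrable deformation, {\it J. Math. Phys.} {\bf 41} (2000).

\bibitem[CV]{CV} O.\,A.~Chalykh and A.\,P.~Veselov, Commutative rings of partial differential operators and Lie algebras, {\it Comm. Math. Phys.} {\bf 126} (1990).

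\bibitem[CM]{CM} J.-Y.~Charbonnel and A.~Moreau, Nilpotent bicone and characteristic submodule of a reductive Lie algebra, {\it Transform. Groups} {\bf 14} (2009).

\bibitem[Co]{Col} M.~Colarusso, The orbit structure of the Gelfand--Zeitlin group on $n\times n$ matrices, {\it Pacific J. Math.} {\bf 250} (2011).

\bibitem[CR]{CR} P.~Crooks and M.~R\"oser, On the fibres of Mishchenko--Fomenko systems, {\it Doc. Math.} {\bf 25} (2020).

\bibitem[FFT]{FFT} B.~Feigin, E.~Frenkel and V.~Toledano Laredo, Gaudin models with irregular singularities, {\it Adv. Math.} {\bf 223} (2010).

\bibitem[GKM]{GKM} M.~Goresky, R.~Kottwitz and R.~MacPherson, Homology of affine Springer fibers in the unramified case, {\it Duke Math. J.} {\bf 121} (2004).

\bibitem[EGA]{EGA} A.~Grothendieck, \'El\'ements de g\'eom\'etrie alg\'ebrique IV$_3$, {\it Publ. Math. IH\'ES} {\bf 28} (1966).

\bibitem[He]{He} J.~Heinloth, Uniformization of $\mathcal G$-bundles, {\it Math. Ann.} {\bf 347} (2010).

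\bibitem[Iz]{Iz} A.~Izosimov, Matrix polynomials, generalized Jacobians, and graphical zonotopes, preprint (2015).

\bibitem[KL]{KL} D.~Kazhdan and G.~Lusztig, Fixed point varieties on affine flag manifolds, {\it Israel J. Math.} {\bf 62} (1988).

\bibitem[KW]{KW} B.~Kostant and N.~Wallach, Gelfand--Zeitlin theory from the perspective of classical mechanics I, in {\it Studies in Lie Theory}, Progr. Math. {\bf 243}, Birkh\"auser, 2006.

\bibitem[La]{La} H.\,G.~Landau, On dominance relations and the structure of animal societies III, {\it Bull. Math. Biophys.} {\bf 15} (1953).

\bibitem[MF]{MF} A.\,S.~Mishchenko and A.\,T.~Fomenko, Euler equations on finite-dimensional Lie groups, {\it Math. USSR-Izv.} {\bf 12} (1978).

\bibitem[Mo]{Mo} A.~Moreau, A remark on Mishchenko--Fomenko algebras and regular sequences, {\it Selecta Math.} {\bf 24} (2018).

\bibitem[Ng]{Ngo} B.\,C.~Ng\^o, Le lemme fondamental pour les alg\`ebres de Lie, {\it Publ. Math. IH\'ES} {\bf 111} (2010).

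\bibitem[PY]{PY} D.\,I.~Panyushev and O.\,S.~Yakimova, Poisson-commutative subalgebras and complete integrability on non-regular coadjoint orbits and flag varieties, {\it Math. Z.} {\bf 295} (2020).

\bibitem[Rm]{Rom} M.~Romagny, Composantes connexes et irr\'eductibles en familles, {\it Manuscripta Math.} {\bf 136} (2011).

\bibitem[Rs]{Ros} W.~Rossmann, Equivariant multiplicities on complex varieties, {\it Ast\'erisque} {\bf 173--174} (1989).

\bibitem[Ry]{Ryb} L.\,G.~Rybnikov, The argument shift method and the Gaudin model, {\it Funct. Anal. Appl.} {\bf 40} (2006).

\bibitem[SW]{SW} G.~Segal and G.~Wilson, Loop groups and equations of KdV type, {\it Publ. Math. IH\'ES} {\bf 61} (1985).

\bibitem[St]{St} R.\,P.~Stanley, Decompositions of rational convex polytopes, {\it Ann. Discrete Math.} {\bf 6} (1980).

\end{thebibliography}

\end{document}
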